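\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}

\title{Cylindrical singularities of Yang--Mills flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that generic cylindrical blowups of the Yang--Mills flow are unique. Suppose that one tangent flow at a singular point is the product of a Euclidean space with a stable shrinking soliton on $\RR^5$ of bounded curvature. Then there is no other tangent flow at that point. In particular, the axis does not depend on the sequence of scales. This holds for every dimension of the Euclidean factor and every compact structure group, with no symmetry, nondegeneracy or type I assumption. We also show that a soliton that is close to such a product on a large ball must split.

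A cylinder has infinitesimal deformations that are unbounded along its axis, and they are hidden among the gauge transformations. We separate the two with a Coulomb gauge that has polynomial bounds. An exact virial identity then obstructs all of the unbounded deformations, other than rotations, at once. In low dimensions the obstruction has a sign, so no formula for the soliton is needed.
\end{abstract}

\maketitle

\section{Introduction}

A singularity of a geometric flow is studied by magnifying it. Compactness gives a limit along some sequence of scales, but it says nothing about the other sequences.
\begin{itemize}
\item Can two sequences of scales at the same point give different limits?
\end{itemize}
When the limit is a cylinder, this includes the question of whether its axis can keep turning. We answer it for stable cylindrical singularities of the Yang--Mills flow. Two things stand in the way:
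\begin{itemize}
\item The linearized equation on a cylinder has unbounded solutions. Thus, the usual reduction to an analytic function of finitely many variables is not available.
\item The equation is degenerate because of the gauge group, and a gauge must be chosen on larger and larger balls.
\end{itemize}

\subsection{Which singularities matter most?}
Let $M^n$ be a closed Riemannian manifold and fix a bundle over $M$ with compact structure group. A family of connections $A(t)$ with curvature $F$ is a Yang--Mills flow if $\partial_t A=-d_A^*F$. The flow exists for all time when $n\leq 4$, \cite{R,Wa}, but can become singular when $n\geq 5$. Throughout, the flow is smooth for $t\in[-T,0)$.

A connection $A$ on $\RR^n$ is a (shrinking) {\it soliton} if
\begin{align}\label{e:phi}
\phi(A):=d_A^*F_A+\frac12\,\iota_xF_A=0\,.
\end{align}
Its pull-backs by $x\to x/\sqrt{-t}$ form a Yang--Mills flow, up to gauge. We say that $A$ is a {\it tangent flow} at $x_0\in M$ if some sequence of parabolic rescalings about $(x_0,0)$ converges to this flow, after gauge transformations, smoothly on compact subsets of $\RR^n\times(-\infty,0)$. The normal coordinates at $x_0$ are fixed, so no rotations are allowed. Weinkove, \cite{We}, showed that such limits exist under the type I bound $|F|\leq C/|t|$.

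Solitons with bounded curvature are flat in dimensions at most four, \cite{CZ,KS1}. A non-flat one can therefore split off at most $n-5$ lines. In the dimension reduction of \cite{KS2}, the smooth models for the largest part of the singular set are the cylinders $\Gamma\times\RR^{n-5}$, where $\Gamma$ is a soliton on $\RR^5$.

Solitons are the critical points of a gaussian energy $\cF$. The second variation is always negative on $\iota_xF$ and on $\iota_uF$, $u\in\RR^n$, since these move the singularity in time and space. A soliton is {\it $\cF$-stable} if these span all of the negative eigenspaces. Following \cite{CM1}, Chen--Zhang and Kelleher--Streets, \cite{CZ,KS1}, proposed the stable solitons as the models for generic singularities. In contrast to mean curvature flow, they are not classified. Our main theorem does not need a classification.

\begin{Thm}\label{t:main}
Let $\Gamma$ be a non-flat $\cF$-stable soliton on $\RR^5$ or $\RR^6$ whose curvature goes to zero at infinity, and let $k\geq1$. If $\Gamma\times\RR^k$ is one tangent flow at $x_0$, then every sequence of rescalings at $x_0$ converges to $\Gamma\times\RR^k$, smoothly and up to gauge.

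On $\RR^5$, it is enough to assume that the curvature of $\Gamma$ is bounded.
\end{Thm}

See Theorem \ref{t:precise} for a more general statement with a rate. Bounded curvature is automatic for type I flows, so Theorem \ref{t:main} covers every type I tangent flow $\Gamma\times\RR^{n-5}$ with $\Gamma$ stable. The soliton may be reducible and may have non-integrable Jacobi fields.

The basic example is Weinkove's explicit $SO(5)$-equivariant soliton on $\RR^5$, \cite{We}; cf.\ \cite{Ga}. Its equivariant stability was proven in \cite{DS}; see also \cite{GS}. Greilhuber and Wallauch, \cite{GW}, recently established its mode stability without symmetry, meaning that all growing modes come from symmetries of the equation. With their result, which we use nowhere else, Theorem \ref{t:main} applies to its product with every $\RR^k$.

Uniqueness gives regularity for the singular set. Let $\Theta(x)$ be the gaussian density at $(x,0)$.

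\begin{Cor}\label{c:lip}
In the setting of Theorem \ref{t:main}, for each $\eta>0$ the set $\{\Theta\geq\Theta(x_0)\}$ is, near $x_0$, an $\eta$-Lipschitz graph over a subset of the axis $\RR^k$.
\end{Cor}

The same estimates show that splitting can be detected on a compact set. A connection has {\it energy ratios at most $E_0$} if $r^{4-n}\int_{B_r(q)}|F|^2\leq E_0$ for every ball.

\begin{Thm}\label{t:rigid}
Let $\Gamma$ be as in Theorem \ref{t:main} and let $E_0>0$. Suppose that a soliton with energy ratios at most $E_0$ is sufficiently $C^1$-close to $\Gamma\times\RR^k$ on a sufficiently large ball. Then, after a rotation and a gauge transformation, it is $\Gamma'\times\RR^k$ for a soliton $\Gamma'$.
\end{Thm}

Some assumption on $\Gamma$ is necessary here. On $(\Gamma\oplus\Gamma)\times\RR$, the two summands can be tilted in opposite directions, giving nearby solitons that do not split. We do not prove uniqueness for such cross-sections. Nor do we treat singularities where energy concentrates along the blowup sequence.

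\subsection{What goes into uniqueness?}
We show that the rescaled flow has finite length. The proof alternates between two steps. Running the flow for a fixed time spreads closeness to a cylinder over a much larger ball, with a worse estimate (Theorem \ref{t:extend}). An inequality at a single time then restores the estimate and bounds the energy by its gradient (Theorem \ref{t:loj}). That inequality has three ingredients:
\begin{enumerate}
\item A virial identity.
\item A bounded analytic family of cross-sections.
\item A Coulomb gauge with polynomial bounds.
\end{enumerate}

\subsection{The virial identity}
On any soliton, and for any vector $u$, we have
\begin{align}\label{e:virialintro}
\int\left(|x|^2-2n+8\right)|\iota_uF|^2\,\e^{-\frac{|x|^2}{4}}=0\,.
\end{align}
The form $\iota_uF$ measures the failure to split in the direction $u$, and \eqref{e:virialintro} says how far from the origin this failure is on average. If a soliton near $\Gamma^m\times\RR^k$ did not split, then $\iota_uF$ would, to leading order, be built from Hermite polynomials on $\RR^k$ of degrees $d\geq1$. Such a polynomial increases the average of $|x|^2$ by $4d$. The identity leaves room for less than $2m-8$. When $m\leq6$, this is a contradiction.

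\subsection{Cross-sections and gauges}
The Jacobi fields of $\Gamma$ itself are handled by a Lyapunov--Schmidt reduction. With the right gauge term, the unbounded coefficients cancel from the nonlinearity, and the reduction can be done among bounded forms. The result is a family of cylinders with uniformly bounded curvature that serve as references for the flow.

We do not solve exactly for a Coulomb gauge relative to the reference. On a ball of radius $R$, each step of Newton's method costs a power of $R$, while the error is exponentially small in $R^2$. A fixed number of steps is enough.

\subsection{Related work}
Proving uniqueness through a \L ojasiewicz inequality goes back to Simon, \cite{Si}. Yang, \cite{Y}, used it for isolated singularities of Yang--Mills connections. For mean curvature flow, Schulze, \cite{Sc}, treated compact tangent flows, Colding--Minicozzi, \cite{CM2}, round cylinders, and Chodosh--Schulze, \cite{CS}, asymptotically conical ones. Theorem \ref{t:main} is the Yang--Mills counterpart of \cite{CM2}. We know of no earlier uniqueness theorem at a given cylindrical singularity of this flow. For the semilinear heat equation, blowup modeled on a cylinder over a non-constant profile was constructed in \cite{MRS}.

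Alternating extension with improvement is due to Colding--Ilmanen--Minicozzi, \cite{CIM}. Fixing a gauge up to a cutoff error by means of polynomial growth bounds, and then using a second order obstruction, is a technique from Colding--Minicozzi's work on Ricci shrinkers, \cite{CM3}. The closest results are those of Fang--Li, \cite{FL}, and Y.~Li, \cite{Li}, on Ricci flow near cylinders over compact Einstein manifolds; see also \cite{BL}. They too control all Hermite degrees by one radial obstruction and use an analytic family of cross-sections, and \cite{Li} has a delayed recursion for the radii like the one in Section \ref{s:last}. Our cross-sections are non-compact and the weight is not constant on them, which is why the dimension enters. Weighted Pohozaev identities like \eqref{e:virialintro} go back to Giga--Kohn, \cite{GK}, and related ones for solitons are in \cite{CZ,KS1}. The energy estimate in Section \ref{s:extend} is in the spirit of \cite{Ko}.

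\section{Jacobi fields and the virial identity}\label{s:jacobi}

In this section, we find the Jacobi fields on a cylinder and show that the quadratic form in \eqref{e:virialintro} is positive on the derivatives of those that grow at least quadratically.

We regard the structure group as a group of orthogonal matrices with the trace inner product, and set $|F|^2=\sum_{i<j}|F_{ij}|^2$. Let $d\mu=(4\pi)^{-n/2}\,\e^{-|x|^2/4}\,dx$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $L^2(\mu)$ inner product and norm, $\|\cdot\|_1$ for the covariant $W^{1,2}(\mu)$ norm, and $\|\cdot\|_{-1}$ for its dual. The norm $|\cdot|_{C^j}$ is the unweighted supremum of the covariant derivatives of order at most $j$. For a difference $A-A'$, derivatives are taken with $A'$.

The standard inequality $\|\,|x|\,w\|\leq C\,\|w\|_1$ implies that $W^{1,2}$ is compact in $L^2$. It also implies that $D_A^*=d_A^*+\frac12\iota_x$, the gaussian adjoint of $d_A$, is bounded from $W^{1,2}$ to $L^2$.

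The gradient of $\cF(A)=\frac12\|F_A\|^2$ is $\phi(A)=D_A^*F_A$, and gauge invariance gives $D_A^*\phi(A)=0$. The linearization of $\phi$ is $L_A=D_A^*d_A+\mathbf F_A$, where $(\mathbf F_A\beta)_j=\sum_i[F_{ij},\beta_i]$. The Weitzenb\"ock formula gives
\begin{align}\label{e:H}
H_A:=L_A+d_AD_A^*=-\cL_A+\frac12+2\,\mathbf F_A\,,\qquad\text{where }\cL_A=\Delta_A-\frac12\nabla_x\,.
\end{align}
When $F_A$ is bounded, $H_A$ has discrete spectrum. If $A$ is also a soliton, then $D_A^*L_A=0$, so that $D_A^*H_A=-\cL_AD_A^*$. Since $-\cL_A=D_A^*d_A$ is positive on the image of $D_A^*$, an eigenform of $H_A$ with nonpositive eigenvalue has $D_A^*w=0$. In particular, $H_A$ and $L_A$ have the same negative eigenspaces. Translating \eqref{e:phi} gives $L_A\,\iota_uF=-\frac12\,\iota_uF$.

\subsection{The model}
From now on, $\Gamma$ is a non-flat soliton on $\RR^m$ with $|F_\Gamma|\to0$ at infinity. We set $n=m+k$, write $x=(y,z)\in\RR^m\times\RR^k$, and let $A_0=\Gamma\times\RR^k$ be the pull-back of $\Gamma$ to $\RR^n$.

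A curvature bound for a Yang--Mills flow on a parabolic ball bounds all $\nabla^jF$ on a smaller one (theorem 2.2 in \cite{We}). Applying this to the flow generated by $\Gamma$, we see that
\begin{align}\label{e:bounded}
F_\Gamma\text{ and }\iota_yF_\Gamma=-2\,d_\Gamma^*F_\Gamma\text{ have bounded covariant derivatives of all orders.}
\end{align}
If $\iota_uF_\Gamma\equiv0$, then $|F_\Gamma|$ is constant in the direction $u$ by the Bianchi identity. Hence, $u\to\iota_uF_\Gamma$ is injective on $\RR^m$.

Let $W_\lambda$ be the $L^2$ kernel of $H_\Gamma+\lambda$ on $\RR^m$. We will assume:
\begin{itemize}
\item[($\star_1$)] $W_{1/2}=\{\iota_uF_\Gamma\,|\,u\in\RR^m\}$.
\item[($\star_2$)] $\int\left(|y|^2-2m+8+4d\right)|w|^2\,d\mu>0$ for all integers $d\geq1$ and $0\ne w\in W_{(d+1)/2}$.
\end{itemize}
Condition ($\star_1$) holds when $\Gamma$ is $\cF$-stable. Condition ($\star_2$) always holds when $m\leq6$.

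Let $\cH_j$ be the Hermite polynomials of degree $j$ on $\RR^k$, i.e., the $\frac j2$-eigenspace of $-\cL$. On the $dz$ components of a form, $H_{A_0}=-\cL_{A_0}+\frac12$ is positive. Separating variables gives the finite orthogonal sum
\begin{align}\label{e:kernel}
\ker H_{A_0}=\cK\oplus\cT\oplus\cG\,,\qquad \cK=W_0\,,\quad\cT=\cH_1\otimes W_{1/2}\,,\quad\cG=\bigoplus_{j\geq2}\cH_j\otimes W_{j/2}\,.
\end{align}
Let $\fp\subset\mathfrak{so}(n)$ be the infinitesimal rotations that map $\RR^m$ to $\RR^k$ and $\RR^k$ to $\RR^m$. By ($\star_1$), the map $V\to\iota_VF_{A_0}$ is an isomorphism from $\fp$ to $\cT$. Thus, $\cT$ tilts the axis. The remaining space $\cG$ is never trivial since it contains $(z_1^2-2)\,\iota_yF_\Gamma$.

\begin{Pro}\label{p:positive}
There exist $c>0$ and a bounded function $\omega\leq|x|^2-2n+8$ so that
\begin{align}
\sum_{a=1}^k\int\omega\,|\partial_{z_a}\gamma|^2\,d\mu\geq c\,\|\gamma\|^2\qquad\text{for all }\gamma\in\cG\,.
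\end{align}
\end{Pro}

\begin{proof}
Write $\partial_{z_a}\gamma=\sum_{|I|\geq1}h_I(z)\,w_I(y)$, where the $h_I\in\cH_{|I|}$ are orthonormal and $w_I\in W_{(|I|+1)/2}$. Split the weight as $(|y|^2-2m+8)+(|z|^2-2k)$. If $|I|=|J|=d$, then integration by parts gives
\begin{align}
\int(|z|^2-2k)\,h_I\,h_J\,d\mu=2\int z\cdot\nabla(h_I\,h_J)\,d\mu=4\,d\,\delta_{IJ}\,,
\end{align}
since $z\cdot\nabla h_I-d\,h_I$ has lower degree. If $|I|\neq|J|$, then $h_I\perp h_J$ and $w_I\perp w_J$, so neither part of the weight gives a cross term. Therefore,
\begin{align}
\int(|x|^2-2n+8)\,|\partial_{z_a}\gamma|^2\,d\mu=\sum_I\int\left(|y|^2-2m+8+4|I|\right)|w_I|^2\,d\mu\,.
\end{align}
By ($\star_2$), the sum over $a$ is positive definite on $\cG$. As $\cG$ is finite dimensional, this remains true when $|x|^2$ is replaced by its minimum with a large constant.
\end{proof}

\subsection{The identity}
We will need \eqref{e:virialintro} for connections that are not solitons.

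\begin{Lem}\label{l:virial}
Let $A$ be a connection on $\RR^n$ where $F$ and $\nabla F$ grow at most polynomially. Given a unit vector $u$, set $x_u=x\cdot u$ and $X=x_u\,(|x|^2-2n+8)\,u-(x_u^2-2)\,x$. Then
\begin{align}
\int\left(|x|^2-2n+8\right)|\iota_uF|^2\,d\mu=\langle\phi(A),\iota_XF\rangle\,.
\end{align}
\end{Lem}

\begin{proof}
For any polynomial vector field $X$, the Bianchi identity and integration by parts give
\begin{align*}
\langle\phi(A),\iota_XF\rangle=\langle F,d_A\iota_XF\rangle=\int\Big\{\sum_{i,j}\partial_iX_j\,(\iota_{e_i}F\cdot\iota_{e_j}F)-\frac12\Big(\operatorname{div}X-\frac{x\cdot X}{2}\Big)|F|^2\Big\}\,d\mu\,.
\end{align*}
For our $X$, the symmetric part of $\partial_iX_j$ is $(|x|^2-2n+8)\,u_iu_j-(x_u^2-2)\,\delta_{ij}$ and
\begin{align}
\operatorname{div}X-\frac{x\cdot X}{2}=-4\,(x_u^2-2)\,.
\end{align}
Since $\sum_i|\iota_{e_i}F|^2=2\,|F|^2$, the two terms containing $x_u^2-2$ cancel.
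\end{proof}

\section{Growth bounds and deformations of the cross-section}\label{s:family}

The next proposition gives the reference connections. All norms on $\cK$ are equivalent, and we write $|\xi|=\|\xi\|$ for $\xi\in\cK$. A subscript $\xi$ on an operator means that it is formed with $A_\xi$.

\begin{Pro}\label{p:family}
There are analytic maps $\xi\to\alpha_\xi\in C^1$ and $\xi\to\kappa(\xi)\in\cK$, defined near $0\in\cK$, with $\alpha_\xi=\xi+O(|\xi|^2)$ and $\kappa=O(|\xi|^2)$, and a constant $\theta\in(0,\frac12]$ so that the following holds. If $A_\xi=\Gamma+\alpha_\xi$, $s_\xi=D_\Gamma^*\alpha_\xi$ and $f(\xi)=\cF(A_\xi)$, then:
\begin{enumerate}
\item Each covariant derivative of $\alpha_\xi$, and of its derivatives in $\xi$, grows at most polynomially, uniformly in $\xi$.
\item $\phi(A_\xi)=\kappa-d_\xi s_\xi$ and $|s_\xi|+|\nabla s_\xi|\leq C\,|\xi|\,|\kappa|\,(1+|y|)^3$.
\item $|\nabla f-\kappa|\leq C\,|\xi|\,|\kappa|$ and $|f(\xi)-f(0)|\leq C\,|\kappa|^{1+\theta}$.
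\end{enumerate}
\end{Pro}

\subsection{Two growth bounds}
Let $\Pi$ be the orthogonal projection to $\cK$.

\begin{Lem}\label{l:bounded}
On $\RR^m$, we have $\cK\subset C^1$, and $(H_\Gamma+\Pi)^{-1}$ is bounded from $C^0$ to $C^1$.
\end{Lem}

\begin{proof}
It is enough to show that $|w|_{C^1}\leq C\,(\|w\|+|H_\Gamma w|_{C^0})$ for $w\in W^{1,2}$. Normalize so that $\|w\|+|H_\Gamma w|_{C^0}=1$. Choose $r$ so that $|2\,\mathbf F_\Gamma|\leq\frac14$ outside $B_r$. Interior estimates give $|w|\leq C_1$ on $B_{r+1}$, and we can take $C_1\geq4$. Outside $B_r$, \eqref{e:H} and the Kato inequality give $\cL|w|\geq\frac14|w|-1$ weakly. Testing this against $(|w|-C_1)_+$ shows that $|w|\leq C_1$ everywhere. It follows that $|\cL_\Gamma w|\leq C$.

For the gradient, pull back both $\Gamma$ and the components of $w$ to $\RR^m\times[-2,-1]$ by $(y,t)\to y/\sqrt{-t}$. This gives a space-time connection and a bounded section $U$ with $(\nabla_t-\Delta)\,U$ bounded. By \eqref{e:bounded}, the curvature components $F_{ij}$ and $F_{ti}$ and their spatial covariant derivatives are bounded. On any unit ball, take the radial gauge at $t=-2$ and extend it by parallel transport in $t$. The connection coefficients and their first spatial derivatives are then bounded independently of the ball. The interior parabolic $L^p$ estimate now bounds $\nabla U$ at $t=-1$.
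\end{proof}

For gauge transformations there is no zeroth order term to help, but the growth is still polynomial.

\begin{Lem}\label{l:poly}
Suppose that $|A-A_0|_{C^1}\leq1$ and $N\geq2$. If $\psi\in W^{1,2}$, $\|\psi\|\leq1$ and $|\cL_A\psi|\leq(1+|x|)^N$, then $|\psi|+|\nabla\psi|\leq C_N\,(1+|x|)^{N+1}$.
\end{Lem}

\begin{proof}
Outside a fixed ball, $\cL|x|^N\leq-\frac12|x|^N$. On that ball, interior estimates bound $\psi$. By the Kato inequality, if $C$ is large, then $|\psi|-C\,|x|^N$ is $\cL$-subharmonic outside the ball and negative on its boundary. Testing against its positive part shows that it is nonpositive there. The gradient bound follows from elliptic estimates on balls of radius $(1+|x|)^{-1}$.
\end{proof}

Let $Z$ be the space of $A_0$-parallel sections of the adjoint bundle. It is finite dimensional, and its elements have constant length and do not depend on $z$. Set $Y=W^{1,2}\cap Z^\perp$. Since $\cL_{A_0}$ has discrete spectrum,
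\begin{align}\label{e:poincare}
\|\psi\|_1\leq C\,\|d_A\psi\|\qquad\text{for all }\psi\in Y\text{, whenever }|A-A_0|_{C^0}\text{ is small.}
\end{align}

\subsection{The family}

\begin{proof}[Proof of Proposition \ref{p:family}]
Expanding in $\alpha$ gives
\begin{align}\label{e:deturck}
\phi(\Gamma+\alpha)+d_{\Gamma+\alpha}D_\Gamma^*\alpha=H_\Gamma\alpha+Q(\alpha)\,,\qquad Q(\alpha)=\alpha*\nabla\alpha+\alpha*\alpha*\alpha\,,
\end{align}
where $*$ denotes multilinear expressions with constant coefficients. Indeed, the only nonlinear terms that involve $y$ are $\frac12[\iota_y\alpha,\alpha]$ from the first summand and $\frac12[\alpha,\iota_y\alpha]$ from the second, and they cancel. Thus, $Q$ is a polynomial map from $C^1$ to $C^0$.

By Lemma \ref{l:bounded} and the analytic inverse function theorem, the equation
\begin{align}
\alpha+(H_\Gamma+\Pi)^{-1}Q(\alpha)=\xi
\end{align}
has a small solution $\alpha_\xi=\xi+O(|\xi|^2)$ in $C^1$ that is analytic in $\xi$. For this solution, \eqref{e:deturck} is equal to $\kappa:=\xi-\Pi\alpha_\xi$. This is the equation in (2). Elliptic estimates on balls of radius $(1+|y|)^{-1}$, for this equation and its derivatives in $\xi$, give (1).

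Apply $D_\xi^*$ to the equation in (2). Since $D_\xi^*\phi(A_\xi)=0$ and $D_\Gamma^*\kappa=0$, we get
\begin{align}
-\cL_\xi s_\xi=D_\xi^*\kappa=\alpha_\xi*\kappa\,.
\end{align}
The right-hand side is bounded by $C\,|\xi|\,|\kappa|$. As $s_\xi\in Y$, \eqref{e:poincare} gives the same bound for $\|s_\xi\|_1$. Lemma \ref{l:poly} then completes (2).

Finally, for $\eta\in\cK$ we have $\partial_\eta f=\langle\kappa-d_\xi s_\xi,\partial_\eta\alpha_\xi\rangle=\langle\kappa,\eta\rangle+O(|\xi|\,|\kappa|\,|\eta|)$. This is the first part of (3). The second part follows from the first and the \L ojasiewicz gradient inequality, \cite{Lo}, for the analytic function $f$.
\end{proof}

We use the same name $A_\xi$ for the pull-back to $\RR^n$. To allow the axis to move, set
\begin{align}
A_p=(\e^{-v})^*A_\xi\quad\text{and}\quad\kappa(p)=\kappa(\xi)\qquad\text{for }p=(\xi,v)\in\cK\times\fp\,.
\end{align}
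We will always have $|p|\leq2\sigma$, where $\sigma>0$ is small depending only on $A_0$. The next lemma will keep $p$ from drifting.

\begin{Lem}\label{l:confine}
There exist $r_*,\eta_*>0$ so that if $|p|\leq2\sigma$ and some gauge transform of $A_p$ is within $\eta_*$ of $A_0$ in $L^2(B_{r_*})$, then $|p|<\sigma$.
\end{Lem}

\begin{proof}
Otherwise, let $r_*\to\infty$ and $\eta_*\to0$. The gauge transformations are bounded in $W^{1,2}_{loc}$. A subsequence converges to a gauge equivalence between $A_0$ and some $A_p$ with $\sigma\leq|p|\leq2\sigma$. It is smooth since both connections are. We will show that $p=0$.

The vectors $u$ with $\iota_uF\equiv0$ form the subspace $\RR^k$ for $A_0$, and they include $\e^v\,\RR^k$ for $A_p$. As $v\in\fp$ is small, $v=0$. Thus, $\alpha_\xi=g^{-1}\nabla g$ for a gauge transformation $g$, where $\nabla=\nabla_{A_0}$. Let $\bar g$ be the $L^2$ projection of the matrix-valued function $g$ to the parallel ones. The spectral gap gives $\|g-\bar g\|\leq C\,|\xi|$. Using $D_{A_0}^*\xi=0$, we get
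\begin{align}
\frac12\,|\xi|^2\leq\langle\alpha_\xi,\xi\rangle=\langle\nabla(g-\bar g),g\,\xi\rangle=-\sum_i\langle g-\bar g,(\nabla_ig)\,\xi_i\rangle\leq C\,|\xi|^3\,.
\end{align}
Since $\sigma$ is small, $\xi=0$.
\end{proof}

\section{Choosing the gauge}\label{s:gauge}

In this section, we choose the gauge, the axis and the cross-section together. The failure of a form $\beta$ to be orthogonal to the corresponding variations is measured by the seminorm
\begin{align}
\rho_\xi(\beta)=\|\Pi_{\cK\oplus\cT}\,\beta\|+\sup\left\{\langle\beta,d_\xi\psi\rangle\,|\,\psi\in Y,\ \|\psi\|_1\leq1\right\}\leq C\,\|\beta\|\,.
\end{align}
Leaving out $Z$ keeps the estimates uniform even when $A_\xi$ has a smaller stabilizer than $A_0$. Below, $R^C$ denotes a power of $R$ whose exponent does not depend on $R$. Constants are absorbed by taking $R$ large.

\begin{Thm}\label{t:gauge}
Given $a>0$, there exists $\ell$ so that the following holds for all large $R$. Suppose that $|p|\leq\sigma$ and $|A-A_p|_{C^\ell(B_{2R})}\leq\e^{-aR^2}$. Then there are $p'=(\xi,v)$ and a smooth form $\beta$ supported in $B_{2R}$ so that $(\e^v)^*A$ is gauge equivalent to $A_\xi+\beta$ on $B_R$, and
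\begin{align}\label{e:gauge}
|p'-p|+|\beta|_{C^2}\leq\e^{-\frac{aR^2}{2}}\,,\qquad\rho_\xi(\beta)\leq C\,\e^{-\frac{R^2}{8}}\,.
\end{align}
\end{Thm}

We begin with the linear problem. Fix $(\xi,v)$. Given $\dot v\in\fp$, let $V\in\mathfrak{so}(n)$ be the derivative of $\e^{-v}\,\e^{v+t\dot v}$ at $t=0$. For $(\eta,\dot v,\psi)\in\cK\times\fp\times Y$, set
\begin{align}\label{e:zeta}
\zeta=\partial_\eta\alpha_\xi+\iota_VF_{A_\xi}+d_\xi\psi\,.
\end{align}

\begin{Lem}\label{l:linear}
If $|(\xi,v)|\leq2\sigma$ and $\beta\in L^2$, then there is a unique $(\eta,\dot v,\psi)$ with $\rho_\xi(\beta-\zeta)=0$. It satisfies $|\eta|+|\dot v|+\|\psi\|_1\leq C\,\rho_\xi(\beta)$. If $\beta\in C^\ell$ with $\ell\geq1$, then
\begin{align}\label{e:psigrowth}
|\nabla^j\psi|\leq C_\ell\,|\beta|_{C^\ell}\,(1+|x|)^{C_\ell}\qquad\text{for }j\leq\ell\,.
\end{align}
\end{Lem}

\begin{proof}
Consider the map from $\cK\times\fp\times Y$ to $(\cK\oplus\cT)\times Y^*$ given by
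\begin{align}
(\eta,\dot v,\psi)\to\left(\Pi_{\cK\oplus\cT}\,\zeta\,,\ \langle\zeta,d_\xi\,\cdot\,\rangle\right)\,.
\end{align}
When $(\xi,v)=0$, the three terms in \eqref{e:zeta} parametrize $\cK$, $\cT$ and $d_{A_0}Y$. These are mutually orthogonal since $D_{A_0}^*$ vanishes on $\ker H_{A_0}$. By \eqref{e:poincare}, the map is then an isomorphism. It depends continuously on $(\xi,v)$ in the operator norm, giving the first two claims.

The functional $\langle\zeta-\beta,d_\xi\,\cdot\,\rangle$ vanishes on $Y$. Hence, it is represented by some $\psi_0\in Z$, and $|\psi_0|\leq C\,\|\beta\|$. This means that
\begin{align}
-\cL_\xi\psi=D_\xi^*\left(\beta-\partial_\eta\alpha_\xi-\iota_VF_{A_\xi}\right)+\psi_0\,.
\end{align}
The right-hand side and its first $\ell-1$ derivatives are bounded by $|\beta|_{C^\ell}$ times a polynomial. Lemma \ref{l:poly} and elliptic estimates on balls of radius $(1+|x|)^{-1}$ give \eqref{e:psigrowth}.
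\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gauge}]
Fix an integer $N\geq\frac1{4a}$, and set $\ell=N+2$ and $\delta=\e^{-aR^2}$. Let $\chi$ be a cutoff function with bounded derivatives that is one on $B_R$ and is supported in $B_{2R}$. Start with $(\xi,v)=p$ and $\beta=\chi\,((\e^v)^*A-A_\xi)$. We will correct these $N$ times.

Suppose that $|\beta|_{C^j}\leq R^C\delta$ with $3\leq j\leq\ell$, and let $(\eta,\dot v,\psi)$ come from Lemma \ref{l:linear}. Pull back $A_\xi+\beta$ by the rotation $U=\e^{-v}\,\e^{v-\dot v}$. Here, the fibers over $x$ and $Ux$ are identified by $A_\xi$-parallel transport along the segment between them. To first order, this subtracts $\iota_VF_{A_\xi}$. Next, apply the gauge transformation generated by $\psi$ that subtracts $d_\xi\psi$ to first order. By Taylor expansion, the result is
\begin{align}
A_{\xi+\eta}+(\beta-\zeta+E)\,,\qquad\text{where }|E|\leq R^C\delta\,\left(|\eta|+|\dot v|+|\psi|\right)\text{ on }B_{2R}\,.
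\end{align}
We used that $\eta$, $\dot v$, $\psi$, $\nabla\psi$, $\beta$ and $\nabla\beta$ are all at most $R^C\delta$ on $B_{2R}$.

Replace $(\xi,v)$ by $(\xi+\eta,v-\dot v)$ and $\beta$ by $\beta^+=\chi\,(\beta-\zeta+E)$. The gauge equivalence on $B_R$ is preserved. By \eqref{e:psigrowth}, we have $|\beta^+|_{C^{j-1}}\leq R^C\delta$. Since $\rho_\xi(\beta-\zeta)=0$,
\begin{align*}
\rho_{\xi+\eta}(\beta^+)\leq C\left(|\eta|\,\|\beta^+\|+\|\chi\,E\|+\|(1-\chi)(\beta-\zeta)\|\right)\leq R^C\delta\,\Big(\rho_\xi(\beta)+\e^{-\frac{R^2}{8}}\Big)\,.
\end{align*}
The last term is the gaussian tail of a form with polynomial growth. For $R$ large, each of the finitely many factors $R^C\delta$ is much less than $\delta^{1/2}$. As $\delta^{N/2}\leq\e^{-R^2/8}$, we get \eqref{e:gauge} after $N$ steps.
\end{proof}

\section{A \L ojasiewicz inequality on cylinders}\label{s:loj}

The main result of this section bounds both the distance to the family $A_p$ and the energy in terms of $\phi$.

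\begin{Thm}\label{t:loj}
In the setting of Theorem \ref{t:gauge}, let $\epsilon=\|\phi(A)\|_{L^2(B_R,\mu)}+\e^{-\frac{R^2}{16}}$. For $R$ large,
\begin{align}
\|\beta\|_1^2+|\kappa(\xi)|&\leq C\,\epsilon\,,\label{e:loj1}\\
|\cF(A_\xi+\beta)-\cF(A_0)|&\leq C\,\Big(\epsilon^\theta+\e^{-\frac{aR^2}{2}}\Big)\,\epsilon\,,\label{e:loj2}
\end{align}
where $C$ depends only on $A_0$.
\end{Thm}

\begin{proof}
Set $\tilde A=A_\xi+\beta$ and $\delta=\e^{-aR^2/2}$. The curvature $\tilde F$ of $\tilde A$ is bounded and $\phi(\tilde A)$ grows at most polynomially. Hence, $\epsilon\leq C$ and $\|\phi(\tilde A)\|\leq C\,\epsilon$. For $\zeta\in W^{1,2}$, expanding $\langle\tilde F,d_{\tilde A}\zeta\rangle$ gives
\begin{align}\label{e:taylor}
\langle\phi(\tilde A),\zeta\rangle=\langle\phi(A_\xi),\zeta\rangle+\langle L_\xi\beta,\zeta\rangle+N(\zeta)\,,
\end{align}
where $N(\zeta)=\langle d_\xi\beta,[\beta\wedge\zeta]\rangle+\frac12\langle[\beta\wedge\beta],d_\xi\zeta+[\beta\wedge\zeta]\rangle$. We will use both of the bounds
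\begin{align}\label{e:N}
|N(\zeta)|\leq C\,\delta\,\|\beta\|_1\,\|\zeta\|_1\qquad\text{and}\qquad|N(\zeta)|\leq C\,\|\beta\|_1^2\,|\zeta|_{C^1}\,.
\end{align}

\smallskip\noindent{\bf Step 1: $\beta$ is close to $\cG$.}
Let $\psi$ be the projection of $D_\xi^*\beta$ to $Z^\perp$. Since $|\beta|_{C^2}\leq1$, we have $\|\psi\|_1\leq C$. Thus, by \eqref{e:gauge},
\begin{align}
\|\psi\|^2=\langle\beta,d_\xi\psi\rangle\leq C\,\rho_\xi(\beta)\leq C\,\epsilon^2\,.
\end{align}
As $D_{A_0}^*\beta$ is orthogonal to $Z$, it follows that $\|D_{A_0}^*\beta\|\leq C\,\epsilon+C\,\sigma\,\|\beta\|$. We also have $\|(L_\xi-L_{A_0})\beta\|_{-1}\leq C\,\sigma\,\|\beta\|_1$ and, by Proposition \ref{p:family}, $\|\phi(A_\xi)\|\leq C\,|\kappa|$. Using these in \eqref{e:taylor}, with the first bound in \eqref{e:N}, gives
\begin{align}
\|H_{A_0}\beta\|_{-1}\leq C\,(\epsilon+|\kappa|)+C\,(\sigma+\delta)\,\|\beta\|_1\,.
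\end{align}
The left-hand side controls the $W^{1,2}$ distance from $\beta$ to the kernel \eqref{e:kernel}. The projection of $\beta$ to $\cK\oplus\cT$ is at most $\rho_\xi(\beta)\leq C\,\epsilon$. Let $\gamma$ be the projection of $\beta$ to $\cG$. Since $\sigma$ and $\delta$ are small, we can absorb to get
\begin{align}\label{e:step1}
\|\beta-\gamma\|_1\leq C\,(\epsilon+|\kappa|)+C\,(\sigma+\delta)\,\|\gamma\|\,.
\end{align}

\smallskip\noindent{\bf Step 2: The obstruction.}
Write $\iota_a$ for contraction with $\partial_{z_a}$, and set $\beta_a=\iota_a\beta$. As $A_\xi$ is pulled back from $\RR^m$,
\begin{align}
\iota_a\tilde F=\partial_{z_a}\beta-d_\xi\beta_a+[\beta_a,\beta]\,.
\end{align}
Since $\iota_a\gamma=0$, this gives $\|\iota_a\tilde F-\partial_{z_a}\gamma\|\leq C\,\|\beta-\gamma\|_1$. On the other hand, Lemma \ref{l:virial} and $\omega\leq|x|^2-2n+8$ give
\begin{align}
\int\omega\,|\iota_a\tilde F|^2\,d\mu\leq C\,\|\phi(\tilde A)\|\leq C\,\epsilon\,.
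\end{align}
Because $\omega$ is bounded, Proposition \ref{p:positive} now implies that
\begin{align}
c\,\|\gamma\|^2\leq C\,\epsilon+C\,\|\beta-\gamma\|_1\left(\|\gamma\|+\|\beta-\gamma\|_1\right)\,.
\end{align}
Inserting \eqref{e:step1} and absorbing once more, we conclude that
\begin{align}\label{e:step2}
\|\beta\|_1^2\leq C\,(\epsilon+|\kappa|^2)\,.
\end{align}

\smallskip\noindent{\bf Step 3: Bounding $\kappa$.}
Take $\zeta=\partial_\eta\alpha_\xi$ in \eqref{e:taylor}, where $\eta\in\cK$ is a unit vector. Then $|\zeta|_{C^1}\leq C$ and $\langle\phi(A_\xi),\zeta\rangle=\partial_\eta f$. Differentiating (2) in Proposition \ref{p:family} gives
\begin{align}
L_\xi\zeta=\partial_\eta\kappa-d_\xi(\partial_\eta s_\xi)-[\zeta,s_\xi]\,.
\end{align}
Here, $\partial_\eta\kappa\in\cK$, and $\partial_\eta s_\xi$ is bounded in $Y$. Thus, the inner products of $\beta$ with the first two terms are at most $C\,\rho_\xi(\beta)$. The one with the last term is at most $C\,\delta\,|\kappa|$. The symmetry of $L_\xi$, the second bound in \eqref{e:N}, and \eqref{e:step2} give
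\begin{align}
\frac12\,|\kappa|\leq|\nabla f|\leq C\,\epsilon+C\,\delta\,|\kappa|+C\,|\kappa|^2\,.
\end{align}
Since $\delta$ and $\kappa$ are small, $|\kappa|\leq C\,\epsilon$. Together with \eqref{e:step2}, this is \eqref{e:loj1}.

\smallskip\noindent{\bf Step 4: The energy.}
The polynomial $P(t)=\cF(A_\xi+t\beta)$ has $|P'''|\leq C\,\delta\,\|\beta\|_1^2$ on $[0,1]$. By the trapezoid rule and \eqref{e:loj1},
\begin{align*}
|P(1)-P(0)|\leq\frac12\left|\langle\phi(\tilde A)+\phi(A_\xi),\beta\rangle\right|+C\,\delta\,\|\beta\|_1^2\leq C\,\epsilon^{\frac32}+C\,\delta\,\epsilon\,.
\end{align*}
Finally, $|P(0)-\cF(A_0)|\leq C\,|\kappa|^{1+\theta}\leq C\,\epsilon^{1+\theta}$ by (3) in Proposition \ref{p:family}.
\end{proof}

\section{Closeness spreads outward}\label{s:extend}

We now return to the flow. In normal coordinates at $x_0$, let $A(\tau)$ be the pull-back of the connection at time $t=-\e^{-\tau}$ by $x\to\e^{-\tau/2}x$. On $B_R$, the rescaled metric and its derivatives differ from the Euclidean ones by $O(R^2\,\e^{-\tau})$. Identify the bundles for different $\tau$ by parallel transport along the space-time curves $\tau\to(\e^{-\tau/2}x,-\e^{-\tau})$. Then
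\begin{align}\label{e:rescaled}
\partial_\tau A=-\phi_\tau\,,
\end{align}
where $\phi_\tau$ is given by \eqref{e:phi} with $d_A^*$ computed in the rescaled metric.

Set $K_0=2+\sup_{|p|\leq2\sigma}|F_{A_p}|_{C^0}$. For $\tau\geq2R^2$, the notion of closeness that we will iterate is:
\begin{itemize}
\item[($\dagger_{\tau,R}$)] $|F|\leq K_0$ on $B_R\times[\tau-1,\tau]$. Moreover, there is a $p$ with $|p|\leq\sigma$ and $|\kappa(p)|\leq\e^{-R^2}$ so that $|A(\tau)-A_p|_{C^1(B_R)}\leq\e^{-R^2}$ in some gauge.
\end{itemize}

\begin{Thm}\label{t:extend}
There exists $c_0=c_0(n)>0$ with the following property. Given $\Lambda\geq2$ and $\ell$, set $\tau_*=2\log(16\Lambda)$. If $R$ is large, ($\dagger_{\tau,R}$) holds, and $\tau'\in[\tau+\tau_*,\tau+\tau_*+1]$, then in some gauge
\begin{align}\label{e:extend}
|A(\tau')-A_p|_{C^\ell(B_{2\Lambda R})}\leq\e^{-c_0R^2}\,.
\end{align}
Furthermore, $|F|\leq K_0$ on $B_{R/4}\times[\tau,\tau']$ and on $B_{2\Lambda R}\times[\tau'-1,\tau']$.
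\end{Thm}

\subsection{Monotonicity and regularity}
We recall the results of Hong--Tian, \cite{HT}; cf.\ \cite{H}, and see section 3 of \cite{KS2} for the form used here. Let $\chi_0$ be a fixed cutoff function on $M$ that is one near $x_0$. Let $\Phi(\tau)$ be $\frac12\int|F|^2\chi_0^2\,d\mu$ for $A(\tau)$, computed with the rescaled metric. The monotonicity formula says that, for a suitable $C$, the function $\cE=\Phi+C\,\e^{-\tau/2}$ satisfies
\begin{align}\label{e:mono}
\cE(\tau_1)-\cE(\tau_2)\geq c\int_{\tau_1}^{\tau_2}\left(\|\chi_0\,\phi_\tau\|^2+\e^{-\frac\tau2}\right)d\tau\,.
\end{align}
The density is $\Theta(x_0)=\lim_{\tau\to\infty}\cE$. Applied at all centers, monotonicity gives a uniform bound $E_0$ for the energy ratios at times close to $0$.

The $\epsilon$-regularity theorem gives an $\epsilon_0>0$ with the following property. Let $G_{q,t}$ be the backward gaussian centered at $(q,t)$, cut off as above. If $r$ is small and
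\begin{align}\label{e:epsreg}
r^2\int_{t-4r^2}^{t-r^2}\int|F|^2\,G_{q,t}<\epsilon_0\,,
\end{align}
then $|F|\leq C\,r^{-2}$ at $(q,t)$. The same holds for flows on $\RR^n$ with bounded energy ratios.

\begin{Lem}\label{l:short}
Given $K$, there exist $t_*>0$ and $K_1\geq K$ so that the following holds for all sufficiently large parabolic rescalings of the flow. If $|F|\leq K$ on $B_1(q)\times[t_1-1,t_1]$, then $|F|(q,t)\leq K_1$ for all negative $t\in[t_1,t_1+t_*]$.
\end{Lem}

\begin{proof}
Take $r^2=t_*\leq\frac14$ in \eqref{e:epsreg}, so that only times in $[t_1-1,t_1]$ appear. The ball $B_1(q)$ contributes at most $C\,K^2r^4$. Its complement contributes at most $C\,E_0\,\e^{-c/r^2}$. Both are small when $t_*$ is.
\end{proof}

The next lemma recovers the derivatives that are lost in Theorem \ref{t:gauge}.

\begin{Lem}\label{l:radial}
Let $A$ and $A'$ be connections on $B_R$ whose curvatures have $j$-th covariant derivatives at most $R^{C_j}$ for each $j$. If $|A-A'|+|F_A-F_{A'}|\leq\delta\leq1$, then $|A-A'|_{C^\ell}\leq R^C\delta^{1/2}$ after a gauge transformation.
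\end{Lem}

\begin{proof}
Put each connection in its radial gauge, starting from the same frame at $0$. The two parallel transports along a ray differ by at most $C\,R\,\delta$, so the new curvatures differ by at most $R^C\delta$. In a radial gauge, $A(x)=\int_0^1t\,\iota_xF(tx)\,dt$. This gives $|A-A'|\leq R^C\delta$. By induction, it also bounds each partial derivative of $A$ and $A'$ by a power of $R$. The claim follows by interpolation.
\end{proof}

\subsection{Comparison with the reference}

\begin{proof}[Proof of Theorem \ref{t:extend}]
Rescale the flow to get a Yang--Mills flow $A_t$ with $A_{-1}=A(\tau)$, in the gauge from ($\dagger_{\tau,R}$). We consider it up to time $t'=-\e^{\tau-\tau'}$. Let $\bar A_t$ be the pull-back of $A_p$ by $(x,t)\to x/\sqrt{-t}$, in the gauge that has no $dt$ component and has $\bar A_{-1}=A_p$. In the Euclidean metric, $\partial_t\bar A+d_{\bar A}^*\bar F$ is the pull-back of $\phi(A_p)$ divided by $-t$. By Proposition \ref{p:family} and $\tau\geq2R^2$, in the actual metric we have
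\begin{align}
\left|\partial_t\bar A+d_{\bar A}^*\bar F\right|\leq R^C\,\e^{-R^2}\qquad\text{on }B_R\times[-1,t']\,.
\end{align}
Moreover, $|\bar F|\leq(K_0-1)/|t|$, and each covariant derivative of $\bar F$ is at most $R^C$.

Set $\beta=A-\bar A$ and $A'=\frac12(A+\bar A)$. Then $F-\bar F=d_{A'}\beta$ exactly, and thus
\begin{align}\label{e:betat}
\partial_t\beta=-d_{A'}^*d_{A'}\beta+\beta*(F+\bar F)+O(R^C\,\e^{-R^2})\,.
\end{align}
Let $t_*$ and $K_1$ come from Lemma \ref{l:short} with $K=K_0\,\e^{\tau_*+1}$. We claim that if $d\geq2$, $B_{2d+1}(q)\subset B_R$, $t_1\leq t'$, and $|F|\leq K_1$ on $B_{2d+1}(q)\times[-2,t_1]$, then
\begin{align}\label{e:claim}
|\beta|+|F-\bar F|\leq R^C\,\e^{-c(n)\,d^2}\qquad\text{on }\{q\}\times[-1,t_1]\,.
\end{align}

To prove this, note first that all $\nabla^jF$ are bounded on $B_{2d}(q)\times[-1,t_1]$. Integrating $\partial_tA$ and $\partial_t\bar A$ in time, we see that $\beta$ and $\nabla\beta$ are at most $R^C$ there. Hence, so is $\nabla(F-\bar F)$. Let $\chi$ be a cutoff function that is one on $B_d(q)$ and is supported in $B_{2d}(q)$. The weight
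\begin{align}
w=\exp\left(-\frac{|x-q|^2}{16\,(1-t)}\right)
\end{align}
satisfies $2\,|\nabla w|^2+w\,\partial_tw\leq0$. Multiply \eqref{e:betat} by $\chi^2w^2\beta$, integrate by parts with respect to Riemannian volume, and absorb the cross term in $|d_{A'}\beta|^2$. This gives
\begin{align}
\frac{d}{dt}\int|\beta|^2\chi^2w^2\leq C\,K_1\int|\beta|^2\chi^2w^2+R^C\,\e^{-\frac{d^2}{16}}\,.
\end{align}
The initial value is at most $R^C\,\e^{-2R^2}$, so $\int_{B_1(q)}|\beta|^2\leq R^C\,\e^{-d^2/16}$ up to time $t_1$. Interpolating with the bound on $\nabla\beta$ gives the bound in \eqref{e:claim} for $\beta$ on $B_{1/2}(q)$. Integrating $F-\bar F=d_{A'}\beta$ against a test form on $B_r(q)$ gives
\begin{align}
|F-\bar F|(q)\leq R^C\,\Big(r+r^{-1}\sup_{B_r(q)}|\beta|\Big)\qquad\text{for }r\leq\frac12\,.
\end{align}
Optimizing in $r$ completes the proof of \eqref{e:claim}.

Now divide $[-1,t']$ into $J$ intervals of length at most $t_*$, where $J$ does not depend on $R$. Initially, $|F|\leq K$ on $B_R\times[-2,-1]$. On each interval in turn, Lemma \ref{l:short} gives $|F|\leq K_1$. Then \eqref{e:claim} with $d=\frac{R}{8J}$ improves this to $|F|\leq K_0/|t|\leq K$, at the cost of reducing the radius by $4d$. After $J$ steps, $|F|\leq K_0/|t|$ on $B_{R/2}\times[-2,t']$. This gives both curvature bounds in the theorem.

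Finally, apply \eqref{e:claim} once more, now with $d=R/10$ and $q\in B_{R/4}$. The exponent that we get depends only on $n$. Dilating $B_{R/4}$ by $|t'|^{-1/2}\geq16\Lambda$ and using Lemma \ref{l:radial} gives \eqref{e:extend}.
\end{proof}

\section{Uniqueness and rigidity}\label{s:last}

We can now prove the general form of the main theorem.

\begin{Thm}\label{t:precise}
Let $\Gamma$ be a non-flat soliton on $\RR^m$ whose curvature goes to zero at infinity and that satisfies ($\star_1$) and ($\star_2$). If $A_0=\Gamma\times\RR^k$ is one tangent flow at $x_0$, then $A(\tau)$ converges to $A_0$ as $\tau\to\infty$, smoothly on compact sets and up to gauge. Moreover, there exists $\nu>0$ so that
\begin{align}\label{e:rate}
\int_\tau^\infty\|\chi_0\,\partial_sA\|\,ds\leq C\,\tau^{-\nu}\,.
\end{align}
\end{Thm}

\begin{proof}
Set $b=2(n+4)$ and $\Lambda^2=32\,b$. Let $\ell$ come from Theorem \ref{t:gauge} with $a=c_0/\Lambda^2$. Decrease $\theta$ so that $\theta\leq\frac{c_0}{4b}$. Smooth convergence along one sequence, together with the bound on the energy ratios, gives $\Theta(x_0)=\cF(A_0)$.

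We will construct times $\tau_j$ and radii $R_j\geq R_0$ so that ($\dagger_{\tau_j,R_j}$) holds. Write
\begin{align}
\epsilon_j=\e^{-bR_j^2}\,,\qquad\cE_j=\cE(\tau_j)-\cF(A_0)\geq0\,,\qquad d_j=(\cE_j-\cE_{j+1})^{\frac12}\,.
\end{align}
First fix $R_0$ large. Then use the given sequence of scales to choose $\tau_0$ so that ($\dagger_{\tau_0,R_0}$) holds with $p=0$ and $\cE_0\leq\epsilon_0^2$.

\smallskip\noindent{\bf Step 1: From $j$ to $j+1$.}
By \eqref{e:mono}, we can choose $\tau_{j+1}\in[\tau_j+\tau_*,\tau_j+\tau_*+1]$ with
\begin{align}\label{e:goodtime}
\|\chi_0\,\phi_{\tau_{j+1}}\|+\e^{-\frac{\tau_j}{4}}\leq C\,d_j\,.
\end{align}
Define $R_{j+1}$ by
\begin{align}\label{e:recursion}
\epsilon_{j+1}=\max\,\{d_j\,,\ \epsilon_j^2\}\,.
\end{align}
Then $R_0\leq R_{j+1}\leq\sqrt2\,R_j$, and $\tau_{j+1}\geq2R_{j+1}^2$ by \eqref{e:goodtime}.

By Theorem \ref{t:extend}, we can apply Theorems \ref{t:gauge} and \ref{t:loj} to $A(\tau_{j+1})$ with radius $\Lambda R_j$. We get a parameter $p_{j+1}=(\xi,v)$ with $|p_{j+1}|\leq2\sigma$ and a form $\beta$. We have $\e^{-\Lambda^2R_j^2/16}=\epsilon_j^2$, and $\phi$ differs from $\phi_\tau$ by at most $R_j^C\,\e^{-\tau_j}$ on this ball. Thus, the number $\epsilon$ in Theorem \ref{t:loj} is at most $C\,\epsilon_{j+1}$.

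By \eqref{e:loj1}, $|\kappa(p_{j+1})|\leq\e^{-R_{j+1}^2}$. Also by \eqref{e:loj1}, on each unit ball centered in $B_{R_{j+1}}$, the unweighted $L^2$ norm of $\beta$ is at most $C\,\e^{-(n+3)R_{j+1}^2}$. Since $|\beta|_{C^2}\leq1$, interpolation bounds the $C^1$ norm there by a constant times the $\frac2{n+4}$ power of this, which is less than $\e^{-R_{j+1}^2}$. The curvature bound comes from Theorem \ref{t:extend}. We have now shown all of ($\dagger_{\tau_{j+1},R_{j+1}}$) except that $|p_{j+1}|\leq\sigma$.

The bound on the energy ratios controls the gaussian tails, so
\begin{align}
|\cE(\tau_{j+1})-\cF(A_\xi+\beta)|\leq C\,\e^{-\frac{\Lambda^2R_j^2}{5}}+C\,\e^{-\frac{\tau_j}{2}}\leq C\,\epsilon_{j+1}^2\,.
\end{align}
Furthermore, $\e^{-a\Lambda^2R_j^2/2}=\e^{-c_0R_j^2/2}\leq\epsilon_j^{2\theta}\leq\epsilon_{j+1}^\theta$. Hence, \eqref{e:loj2} gives
\begin{align}\label{e:discrete}
\cE_{j+1}\leq C\,\epsilon_{j+1}^{1+\theta}\,.
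\end{align}

\smallskip\noindent{\bf Step 2: Summing.}
Set $X_i=\cE_i+\frac12\,\epsilon_i^2$. By \eqref{e:recursion}, $\epsilon_{i+1}^2\leq d_i^2+\frac14\,\epsilon_i^2$. Combining this with \eqref{e:discrete}, we get for $1\leq i\leq j$ that
\begin{align}\label{e:X}
X_i-X_{i+1}\geq\frac14\,\epsilon_i^2\qquad\text{and}\qquad X_i\leq C\,\epsilon_i^{1+\theta}\,.
\end{align}
With $\vartheta=\frac{\theta}{1+\theta}$, concavity gives
\begin{align}\label{e:telescope}
X_i^\vartheta-X_{i+1}^\vartheta\geq\vartheta\,X_i^{\vartheta-1}\,(X_i-X_{i+1})\geq c\,\epsilon_i\,.
\end{align}
By \eqref{e:rescaled}, \eqref{e:mono} and the Cauchy--Schwarz inequality,
\begin{align}\label{e:length}
\int_{\tau_0}^{\tau_{j+1}}\|\chi_0\,\partial_\tau A\|\,d\tau\leq C\sum_{i=0}^jd_i\leq C\sum_{i=1}^{j+1}\epsilon_i\leq C\,X_1^\vartheta+C\,\epsilon_0\leq C\,\epsilon_0^{2\vartheta}\,.
\end{align}
The constants do not depend on $R_0$ or $j$. Thus, if $R_0$ is large, then $A(\tau_{j+1})$ is within $\frac12\eta_*$ of $A_0$ in $L^2(B_{r_*})$. It is also within $\frac12\eta_*$ of a gauge transform of $A_{p_{j+1}}$. Lemma \ref{l:confine} gives $|p_{j+1}|<\sigma$, which closes the induction.

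\smallskip\noindent{\bf Step 3: Convergence.}
By \eqref{e:X}, $X_i-X_{i+1}\geq c\,X_i^{2/(1+\theta)}$, so that $X_i\leq C\,i^{-(1+\theta)/(1-\theta)}$. Summing \eqref{e:telescope} from $i$ on, and using that $\tau_{i+1}-\tau_i\leq\tau_*+1$, gives \eqref{e:rate}. In particular, in the gauge \eqref{e:rescaled}, $A(\tau)$ has a limit $A_\infty$ in $L^2_{loc}$.

Since $\epsilon_j\to0$, we have $R_j\to\infty$. By Theorem \ref{t:extend}, $|F|\leq K_0$ on any fixed ball for all large $\tau$. Hence, every sequence of rescalings has a subsequence that converges smoothly after gauge transformations, and the limit is self-similar by \eqref{e:mono}. These gauge transformations are bounded in $W^{1,2}_{loc}$, so the limiting soliton is gauge equivalent to $A_\infty$. One such limit is $A_0$. Therefore, each of them is gauge equivalent to $A_0$, and the equivalence is smooth since both connections are.
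\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Stability gives ($\star_1$) and $m\leq6$ gives ($\star_2$), so Theorem \ref{t:precise} applies. It remains to show that bounded curvature implies decay when $m=5$.

The soliton $\Gamma$ inherits bounded energy ratios from the flow. Consider the flow that it generates and a point $(u,0)$ with $|u|=1$. This flow has $|F|\leq C/|t|$, so a sequence of rescalings about $(u,0)$ converges smoothly. By monotonicity, the limit is a soliton. It is a limit of translates of $\Gamma$ by $\lambda u$ with $\lambda\to\infty$. The bounds \eqref{e:bounded} only used bounded curvature, so $\iota_yF_\Gamma$ is bounded and the limit has $\iota_uF=0$. It is therefore pulled back from a soliton on $\RR^4$, which is flat by Lemma \ref{l:virial}. Thus, the density at $(u,0)$ is zero, and the curvature is bounded near $(u,0)$ by $\epsilon$-regularity. Covering the unit sphere and scaling gives $|F_\Gamma|\leq C\,|y|^{-2}$.
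\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lip}]
The iteration used only two facts about the center: that ($\dagger_{\tau_0,R_0}$) holds with $p=0$, and that $0\leq\cE-\cF(A_0)\leq\epsilon_0^2$ on $[\tau_0,\infty)$. We can choose $\tau_0$ so that the upper bounds at $x_0$ are strict. Both facts then hold at each point of $S=\{\Theta\geq\Theta(x_0)\}$ near $x_0$. Since $\epsilon_0$ can be taken arbitrarily small, \eqref{e:length} shows that rescalings about points $x_i\in S$ with $x_i\to x_0$, at any scales going to zero, converge smoothly up to gauge to the flow of $A_0$.

If the corollary failed, there would be $x_i\neq x_i'$ in $S$, both converging to $x_0$, where the directions from $x_i$ to $x_i'$ converge to a unit vector $(u,u')\in\RR^m\times\RR^k$ with $u\neq0$. Rescale about $x_i$ so that $x_i'$ is at distance one. For each $r>0$, monotonicity at $x_i'$ gives
\begin{align}
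0<\Theta(x_0)\leq\limsup_{i\to\infty}\Theta(x_i')\leq\frac12\int|F_\Gamma(y+u/r)|^2\,d\mu\,.
\end{align}
This is a contradiction since the right-hand side goes to zero with $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rigid}]
Let $A$ be the soliton. The flow that it generates has $A(\tau)=A$ for every $\tau$, the metric is Euclidean, and Lemma \ref{l:short} holds with constants depending on $E_0$. The assumption gives ($\dagger_{\tau,R_0}$) with $p=0$ and $R_0$ large. Run Step 1 in the proof of Theorem \ref{t:precise} with $\phi=0$ and $d_j=0$, so that $R_{j+1}=\sqrt2\,R_j$. The lower bounds on $\tau_j$ were only used for the errors coming from $M$ and are not needed. Since $A$ itself is close to $A_0$ on $B_{r_*}$, Lemma \ref{l:confine} gives $|p_j|<\sigma$ at every step.

A subsequence of the $p_j$ converges to some $p$ with $\kappa(p)=0$, and $A$ is gauge equivalent to $A_p$. By (2) in Proposition \ref{p:family}, this is a rotation of $\Gamma'\times\RR^k$ for a soliton $\Gamma'$.
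\end{proof}

\end{document}
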